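\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[breaklinks]{hyperref}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\cut}{cut}
\newcommand{\Route}{\mathrm{Route}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Fast R\"acke Decompositions of Sparse Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a distribution over decomposition trees with the optimal congestion $O(\log n)$ in $O(m^{1+\varepsilon})$ time, for every fixed $\varepsilon>0$. This gives $O(\log n)$-competitive oblivious routing and $O(\log n)$-approximate minimum bisection within the same time. The main ingredient is a way of lengthening the edges of a graph so that its hierarchical CKR partitions can be routed on walks that are both short and lightly congested.
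\end{abstract}

\section{Introduction}\label{sec:intro}

Cut and routing problems tend to be easy on trees. It is therefore useful to replace a capacitated graph by a tree that has similar cuts and can be simulated in the graph. The sharpest results of this kind use a random tree.

Let $G=(X,E,c)$ be a connected undirected graph with $n$ vertices, $m$ edges, and capacities $c$. Denote by $\partial S$ the set of edges leaving $S\subseteq X$.

\begin{definition}
A \emph{decomposition tree} of $G$ is a rooted tree $T$ whose leaves are the vertices of $G$. Every node $t$ has a \emph{portal} $p(t)\in X$, and every leaf is its own portal. Every non-root node $t$ has a walk $W_t$ in $G$ from $p(t)$ to the portal of its parent. The edge above $t$ has capacity $c(\partial S_t)$, where $S_t$ is the set of leaves below $t$. Put
\[ \load_T(e)=\sum_t c(\partial S_t)\cdot(\text{number of times $W_t$ traverses $e$}). \]
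The \emph{congestion} of a random decomposition tree is $\max_e \mathbb E[\load_T(e)]/c(e)$.
\end{definition}

R\"acke~\cite{R08} proved that congestion $O(\log n)$ is always attainable, and this is optimal already on grids~\cite{BL,MMVW}. His algorithm is a multiplicative weights loop. Each iteration assigns lengths to the edges and computes a tree of Fakcharoenphol, Rao and Talwar~\cite{FRT}, which is a hierarchy of the partitions of Calinescu, Karloff and Rabani~\cite{CKR}. Mendel and Schwob~\cite{MS} showed how to sample these partitions in near-linear time, and listed R\"acke's construction among their uses. This makes each iteration fast. However, a single tree may overload an edge by a polynomial factor, so the loop runs for $\tilde O(m)$ iterations and takes $\tilde O(m^2)$ time. As far as we know, all the faster constructions for sparse graphs give up the $O(\log n)$ bound. We show that this is unnecessary.

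\begin{theorem}\label{thm:main}
Fix $0<\varepsilon<1/2$. Suppose $G$ has positive integer capacities bounded by a polynomial in $n$. In $O(m^{1+\varepsilon})$ expected time one can construct a distribution over decomposition trees of $G$ whose congestion, with high probability, is at most $C_\varepsilon\log n$, where $C_\varepsilon=(1/\varepsilon)^{O(1/\varepsilon)}$. A tree, with its walks given implicitly, can then be sampled in $O(m\log^2 n)$ time.
\end{theorem}

We do not know whether an absolute constant in place of $C_\varepsilon$ is possible in $m^{1+o(1)}$ time. Decomposition trees have many applications, and we work out two of them.

\subsubsection*{Oblivious routing.}
An oblivious routing fixes a distribution over walks for every pair of vertices, before the traffic is known. It is $q$-competitive if it routes every multicommodity demand with at most $q$ times the optimal congestion. The optimal ratio in general graphs is $\Theta(\log n)$~\cite{R08,BL,MMVW}.

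Faster algorithms have had larger ratios. R\"acke, Shah and T\"aubig~\cite{RST} obtain $O(\log^4 n)$ in almost linear time, and Goranci et al.~\cite{GHRSS} obtain $O(\log^2 n)$ in $\tilde O(m^{3/2})$ time. For single-commodity congestion, Henzinger, M\"unk and R\"acke~\cite{HMR} obtain $O(\log^2n\log\log n)$ in near-linear time. The ratio $O(\log n)$ is known in near-linear time when the objective is the total length of the routing~\cite{KPR}.

\subsubsection*{Minimum bisection.}
Here one seeks a set of exactly $n/2$ vertices whose boundary has minimum capacity. R\"acke's trees give an $O(\log n)$ approximation, the best ratio known to us in polynomial time. The faster decompositions of M\k{a}dry~\cite{Madry} lose a power of $\log n$ that grows as the running time approaches linear.

\begin{theorem}\label{thm:apps}
Let $G$ and $\varepsilon$ be as in Theorem~\ref{thm:main}. The following hold with high probability.
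\begin{enumerate}
\item An $O(C_\varepsilon\log n)$-competitive oblivious routing can be constructed in $O(m^{1+\varepsilon})$ expected time. The walk of a given pair can be sampled in $O(\log^2n)$ time, plus $O(\log n)$ time per edge.
\item Given $0<s<n$, a set of exactly $s$ vertices whose boundary capacity is within a factor $O(C_\varepsilon\log n)$ of the minimum can be found in $\tilde O(m+n^{1+\varepsilon})$ expected time.
\end{enumerate}
\end{theorem}

Our proof reduces the number of iterations to $m^{O(\varepsilon)}$. We spread the portal of each cluster over many vertices, which turns the hierarchy into a sparse demand of bounded degree. Either most of this demand can be routed on short walks with congestion $m^{O(\varepsilon)}$, or a tiny increase in the lengths pulls many of its pairs apart. A counting argument shows that the second outcome cannot recur often. A small part of the demand stays unrouted in each iteration. We keep the average of these remainders small across every cut, and route it at the end.

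The alternative between routing and lengthening comes from the theory of length-constrained expanders of Haeupler, R\"acke and Ghaffari~\cite{HRG}. The counting argument is due to Haeupler, Hershkowitz and Tan~\cite{HHT}, and was sharpened in~\cite{BHHT}. Our routing subroutine is close in content to the constant-hop cut-matching game of~\cite{HHG} and the multicommodity flow algorithm of~\cite{HHLRS}, and it recurses on small groups of terminals as in~\cite{GKS}. We prove it in the form we need. What is new is the reduction in Section~\ref{sec:hier}, which loses only a constant factor over the stretch of the hierarchy.

\subsection*{Outline of the paper.}
Section~\ref{sec:prelim} fixes the notation and states the results we quote. The routing subroutine is given in Section~\ref{sec:route}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:hier}, and Theorem~\ref{thm:apps} in Section~\ref{sec:apps}.

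\section{Preliminaries}\label{sec:prelim}

As in~\cite{MS}, we use a unit-cost real RAM with truncation. Throughout, $k$ is a fixed, sufficiently large integer; in the end $k=\Theta(1/\varepsilon)$. We assume that $m$ is large in terms of $k$, since smaller graphs can be handled by~\cite{R08}. Thus factors of the form $m^{o(1)}$, including all functions of $k$, can be absorbed in $m^{1/k^2}$. The constants hidden in exponents such as $O(1/k)$ are absolute.

A \emph{length function} is a map $\omega:E\to[0,\infty)$. Its shortest-path distance is $\rho_\omega$, and we put
\[ \vol(\omega)=\sum_e c(e)\omega(e),\qquad \nu_\omega(x)=\sum_{e\ni x}c(e)\omega(e),\qquad \nu_\omega(S)=\sum_{x\in S}\nu_\omega(x). \]
A \emph{demand} $D$ is a list of pairs of vertices, each with a nonnegative amount. We write $|D|$ for the total amount, $D(S)$ for the amount of the pairs with exactly one end in $S$, and $\langle D,\rho\rangle$ for the sum of amount times distance. A \emph{routing} divides each amount among walks joining its pair. It puts a load $f(e)$ on every edge, and its congestion is $\max_e f(e)/c(e)$. A routing of congestion $1$ implies $\langle D,\rho_\omega\rangle\le\vol(\omega)$ for every $\omega$.

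We use four known results.

\begin{lemma}[\cite{MN,MS}]\label{lem:ckr}
Given positive lengths and $\Delta>0$, a CKR partition $P$ with blocks of diameter at most $\Delta$ can be sampled in $O(m\log n+n\log^2n)$ expected time. For $t\le\Delta/8$, the closed ball $B(x,t)$ is contained in the block $P(x)$ with probability at least $n^{-16t/\Delta}$.
\end{lemma}

Given an ordering of $X$, let $L(x)$ be the list of vertices that are strictly closer to $x$ than all the vertices preceding them.

\begin{lemma}[\cite{Cohen,MS}]\label{lem:lists}
Given positive lengths and a uniformly random ordering, all the lists $L(x)$, with the distances from $x$ to their entries, can be computed in $O(m\log n+n\log^2n)$ expected time. With high probability every list has $O(\log n)$ entries.
\end{lemma}

\begin{lemma}[\cite{CKLPPS}]\label{lem:mcf}
In a digraph with $M$ arcs whose capacities and costs are integers of magnitude at most $U$, an integral minimum cost circulation and optimal vertex potentials can be found in $M^{1+o(1)}\log^{O(1)}U$ expected time.
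\end{lemma}

The potentials are distances in the residual graph; see also~\cite{BNW}.

\begin{lemma}[\cite{RST}]\label{lem:rst}
In $m^{1+o(1)}$ time one can compute a laminar family $\mathcal L$ of nonempty proper subsets of $X$ such that, for some $Q=\log^{O(1)}n$, the following hold with high probability. Every vertex belongs to at most $Q$ sets of $\mathcal L$. Every demand with $D(S)\le c(\partial S)$ for all $S\in\mathcal L$ has a routing of congestion at most $Q$.
\end{lemma}

Flow paths are too long to write down, so we store them as follows. An integral flow can be made acyclic in near-linear time~\cite{ST}. At every vertex, number the entering units arc by arc, number the leaving units likewise, and let the $i$-th entering unit continue as the $i$-th leaving one. We call the resulting paths \emph{stored paths}. Binary search lists a stored path in logarithmic time per edge. We can also sweep the vertices in topological order, keeping the units of each arc in a balanced tree that supports splitting, concatenation and sums. This finds the endpoints of all the paths, and the edge loads under any weighting of the paths, in time near-linear in the number of edges and paths.

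The next lemma is from~\cite{HHT,BHHT}. We include its short proof.

\begin{lemma}\label{lem:match}
Let $r\ge2$, and let $M_1,M_2,\ldots$ be matchings on $N$ points. Suppose that no edge of $M_t$ has its ends joined by a walk of fewer than $2r$ edges in $M_1\cup\dots\cup M_{t-1}$. Then $\sum_t|M_t|\le rN^{1+1/r}$.
\end{lemma}
\begin{proof}
Call a walk \emph{increasing} if the indices of its edges strictly increase. Suppose two increasing walks of $r$ edges have the same start and end. Remove their common final part. Their last edges now share a vertex, and so have different indices. The edge with the larger index violates the hypothesis. Hence there are at most $N^2$ increasing walks of $r$ edges.

Next, put a marker on each point, and process the matchings in order, swapping the markers across every edge. The markers follow increasing walks whose total length is twice the number of edges. So a set of edges containing no increasing walk of $r$ edges has size at most $(r-1)N/2$.

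Keep each edge with probability $p=N^{-1/r}$, and then delete one edge from each surviving increasing walk of $r$ edges. Taking expectations gives $p\sum_t|M_t|-p^rN^2\le(r-1)N/2$.
\end{proof}

\section{Fast routing on short walks}\label{sec:route}

In this section capacities may be positive reals.

\begin{theorem}\label{thm:route}
There is an absolute constant $C_0$ with the following property. Suppose we are given a capacitated graph, lengths $\omega$, numbers $h>0$ and $0<\eta<1$, and a demand $D$ with at most $P$ pairs. Assume $P\ge n+m$ and $\max_e c(e)\le P^{O(1)}|D|$, and put $N=2P/\eta$. In $N^{1+O(1/k)}$ expected time one can write $D=D^{\rm rt}+D^{\rm sep}+D^{\rm err}$, where $|D^{\rm err}|\le\eta|D|$, and find:
\begin{enumerate}
\item a routing of $D^{\rm rt}$ with congestion at most $N^{C_0/k}/\eta$, in which every walk has $\omega$-length at most $k^{O(k)}h$ and consists of $k^{O(k)}$ stored paths;
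\item lengths $z$ with $\vol(z)\le\eta h|D|$, such that every pair of $D^{\rm sep}$ has $\rho_{\omega+z}$-distance at least $h$.
\end{enumerate}
\end{theorem}

We first treat positive integer capacities bounded by $N^{O(1)}$, and at most $N$ pairs $(s_i,t_i)$ of unit amount. The ends of the pairs are regarded as distinct \emph{terminals}, even if they lie at the same vertex. Put
\[ r=k^2,\qquad \gamma=(2N)^{1/r},\qquad \Delta=32r^2. \]

\begin{lemma}\label{lem:far}
Let $H$ be an unweighted graph on at most $2N$ vertices, with $a$ pairs, each at distance greater than $\Delta$. We can find a set $I$ of at least $a/(8\gamma)$ of the pairs such that $s_i$ and $t_j$ are at distance greater than $2r$ for all $i,j\in I$. The expected time is $O(\gamma)$ times a near-linear function of the size of the input.
\end{lemma}
\begin{proof}
Sample a CKR partition of each component at scale $\Delta$, and color every block red or blue at random. Put $i$ in $I$ if $B(s_i,2r)$ lies in a red block and $t_i$ lies in a blue block. The distance condition follows. The terminals $s_i,t_i$ are always in different blocks, so Lemma~\ref{lem:ckr} gives $\mathbb E|I|\ge a/(4\gamma)$. Since $|I|\le a$, we have $|I|\ge a/(8\gamma)$ with probability at least $1/(8\gamma)$. Repeat until this happens.
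\end{proof}

\begin{lemma}\label{lem:flow}
Given lengths $\omega$, a number $h>0$, a positive integer $\kappa$, and a set $I$ of pairs, one minimum cost circulation yields one of the following:
\begin{enumerate}
\item[(a)] at least $|I|/4$ stored paths, joining distinct sources $s_i$ to distinct sinks $t_j$, with lengths at most $2h$ and congestion at most $\kappa$;
\item[(b)] lengths $z$ with $\vol(z)\le h|I|/(4\kappa)$, and at least $|I|/2$ pairs satisfying $\rho_{\omega+z}(s_i,t_i)\ge h$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tilde\omega$ be $\min\{\omega,2h\}$ rounded down to a multiple of $h/n$. Replace each edge $e$ by two opposite arcs of capacity $\kappa c(e)$ and cost $\tilde\omega(e)$. Add unit arcs of cost $0$ from a new vertex $s^*$ to each source, and from each sink to a new vertex $t^*$. Add an arc from $t^*$ to $s^*$ of capacity $|I|+1$ and cost $-h$. Apply Lemma~\ref{lem:mcf}, and cancel the cycles inside the original graph. Let $\phi$ be the potentials, with $\phi(s^*)=0$. Thus $\phi(v)-\phi(u)$ is at most the cost of $(u,v)$ if that arc is unsaturated, and at least its cost if it carries flow. Define
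\[ z(uv)=\max\{0,\,|\phi(u)-\phi(v)|-\tilde\omega(uv)\}. \]
We have $\phi(t^*)\ge h$, with equality if there is any flow. Hence a used source has potential at least $0$, and a used sink has potential at most $h$. Every flow path therefore has $(\tilde\omega+z)$-length at most $h$, and so has $\omega$-length at most $2h$. If there are at least $|I|/4$ paths, we have (a).

Otherwise at least $|I|/2$ pairs have both terminals unused. For these pairs $\phi(s_i)\le0$ and $\phi(t_i)\ge h$, so $\rho_{\omega+z}(s_i,t_i)\ge h$. Edges with $z>0$ are saturated. Thus $\kappa\vol(z)$ is the total $z$-length of the paths, which is at most $h|I|/4$.
\end{proof}

We now define a procedure $\Route_i$, for $0\le i\le k$, which handles up to $g^i$ pairs, where $g=\lceil N^{1/k}\rceil$. It \emph{resolves} each pair, either by routing it or by separating it. Its parameters are
\begin{gather*}
h_0=2\Delta,\qquad \eta_0=\frac1{128\gamma h_0},\qquad R=300r\gamma^2,\qquad \beta_i=(2h_0)^i,\\
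K_0=1,\qquad K_i=3\gamma R^2\beta_iK_{i-1}/\eta_0 .
\end{gather*}
Note that $R=N^{O(1/k^2)}$, $\beta_k=k^{O(k)}$, and $K_k=N^{O(1/k)}$.

The procedure $\Route_0$ routes its single pair on a shortest path if the distance is less than $h$, and returns $z=0$. For $i\ge1$ the procedure is Algorithm~\ref{alg:route}. It takes the pairs in batches, embeds a small graph $H$ on the terminals of a batch, and recurses in $H$. Between batches it lengthens the used edges, as in~\cite{GK}.

\begin{algorithm}[ht]
\caption{$\Route_i$}\label{alg:route}
\begin{algorithmic}[1]
\REQUIRE A capacitated graph, lengths $\omega$, threshold $h$, accuracy $\eta$, and $q\le g^i$ pairs
\ENSURE Walks for some of the pairs, and lengths that separate the others
\STATE $\omega'(e):=\omega(e)+\eta hq/(3|E|c(e))$ for all $e$; $z:=0$; $K:=K_i/(\gamma\eta)$\label{ln:init}
\WHILE{some pair is unresolved}
\STATE $B:=$ as many unresolved pairs as possible, up to $g^{i-1}$; $a:=|B|$
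\STATE $H:=$ the edgeless graph on the $2a$ terminals of $B$
\WHILE{more than $a/2$ pairs of $B$ are unresolved}\label{ln:inner}
\STATE Obtain $I$ from Lemma~\ref{lem:far}, applied to $H$ and these pairs
\STATE Apply Lemma~\ref{lem:flow} to $\omega'$, $h$ and $I$, with $\kappa=\lceil2/\eta\rceil$
\IF{the outcome is (b)}
\STATE Add its lengths to $z$, and mark its separated pairs as resolved
\ELSE
\STATE For each path, add to $H$ an edge joining its two terminals
\STATE Run $\Route_{i-1}$ on $H$ and the unresolved pairs of $B$, with unit capacities and lengths, threshold $h_0$, and accuracy $\eta_0$
\STATE Output the returned walks, with each edge of $H$ replaced by its path, and mark their pairs as resolved
\STATE Delete from $H$ the edges whose returned length is at least $1$
\ENDIF
\ENDWHILE
\STATE $\omega'(e):=\omega'(e)\bigl(1+f(e)/(Kc(e))\bigr)$, where $f$ is the load of the walks output for this batch\label{ln:mult}
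\ENDWHILE
\RETURN $z+\omega'-\omega$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:unit}
The walks output by $\Route_i$ have length at most $\beta_ih$ and congestion at most $K_i/\eta$. The returned lengths have volume at most $\eta hq$, and adding them to $\omega$ puts every unrouted pair at distance at least $h$. The expected running time of $\Route_k$ is $N^{1+O(1/k)}$.
\end{lemma}
\begin{proof}
We use induction on $i$, the case $i=0$ being immediate.

Whenever line~\ref{ln:inner} is reached, the unresolved pairs of $B$ are at distance greater than $\Delta$ in $H$, as Lemma~\ref{lem:far} requires. Indeed, a recursive call puts them at distance at least $2\Delta$, and the edges that we keep have total length less than $2$ each.

We claim that a batch takes at most $R$ rounds. In every round $|I|\ge a/(16\gamma)$, so at most $32\gamma$ rounds have outcome (b). A round with outcome (a) adds a matching of at least $a/(64\gamma)$ edges, and deletes at most $\eta_0h_0a=a/(128\gamma)$ edges. An added edge joins terminals that were at distance greater than $2r$ in $H$. Hence, at any time, the undeleted edges satisfy Lemma~\ref{lem:match}, and number at most $2ra\gamma$. So at most $256r\gamma^2$ rounds have outcome (a), proving the claim.

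A walk returned by the recursion has at most $\beta_{i-1}h_0$ edges. Each becomes a path of $\omega'$-length at most $2h$. Thus the output walks have $\omega'$-length, and hence $\omega$-length, at most $\beta_ih$.

Within one batch, an edge of $H$ is used at most $RK_{i-1}/\eta_0$ times. The paths of all the edges ever added to $H$ have congestion at most $R\kappa\le3R/\eta$. The batch therefore has congestion at most $K$. Since $1+x\ge2^x$ on $[0,1]$, line~\ref{ln:mult} multiplies $\omega'(e)$ by at least $2^{f(e)/(Kc(e))}$. An edge is used only when $\omega'(e)\le2h$, and initially $\omega'(e)\ge h/N^{O(1)}$. The total congestion is thus $O(K\log N)$, which is at most $\gamma K=K_i/\eta$.

Line~\ref{ln:init} adds volume $\eta hq/3$. Line~\ref{ln:mult} adds at most $\beta_ih/K\le\eta h/3$ per routed pair. Outcome (b) adds at most $h/(2\kappa)\le\eta h/4$ per separated pair. The total is at most $\eta hq$. Separated pairs stay separated because lengths only increase.

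Finally, a call has at most $2g+O(\log N)\le3g$ batches. Hence there are at most $(3gR)^{k-i}$ calls to $\Route_i$, each on a graph of size $O(Rg^i)$. Excluding recursion, one such call takes $g^{i+1}N^{O(1/k^2)}$ expected time. The total is $g^{k+1}N^{O(1/k)}=N^{1+O(1/k)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:route}]
Put $\mu=|D|/N$, and round every amount down to a multiple of $\mu$. The loss $D^{\rm err}$ is at most $P\mu\le\eta|D|$, and at most $N$ units remain. Remove the edges of capacity less than $\mu$, and set $z=h$ on them. This contributes volume at most $m\mu h\le\eta h|D|/2$. Give every other edge the capacity $\lfloor c(e)/\mu\rfloor\ge c(e)/(2\mu)$, and run $\Route_k$ with accuracy $\eta/4$. In the original capacities the returned lengths have volume at most $2\mu\cdot\eta hN/4=\eta h|D|/2$, and the congestion is at most $4K_k/\eta$. Each walk consists of at most $\beta_k$ stored paths.
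\end{proof}

\section{Hierarchical partitions of small congestion}\label{sec:hier}

We return to the graph of Theorem~\ref{thm:main}. Call $\omega$ \emph{admissible} if $c(e)\omega(e)\ge1/m$ for all $e$, and $\vol(\omega)\le8$. The diameter is then at most $8$. We use the \emph{levels} $j_0\le j\le3$, where $j_0$ is the largest integer with $2^{j_0+1}<1/(m\max_ec(e))$. Their number is $J=O(\log n)$. Put $\Delta_j=2^{j+2}$.

Place at each vertex $x$ a set of \emph{tokens}, numbered from $1$ to $\lceil m\nu_\omega(x)\rceil$. There are at most $2m\nu_\omega(x)$ tokens at $x$, and at most $32m$ in all. Increasing the lengths only adds tokens.

A \emph{hop} is a pair of tokens labeled by a level. A \emph{hop tree} is defined like a decomposition tree, except that $W_t$ is a sequence of hops, each starting at the vertex where the previous one ends. The \emph{demand} of a random hop tree gives each hop the amount
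\[ \mathbb E\sum_t c(\partial S_t)\cdot(\text{number of occurrences of the hop in }W_t). \]
Given a routing of this demand, replace each occurrence of a hop by one of its walks, chosen with probability proportional to the amount it carries. This yields a random decomposition tree whose expected loads are the loads of the routing. It therefore suffices to find a random hop tree and route its demand.

\begin{lemma}\label{lem:hop}
Given admissible lengths $\omega$, we can construct in $m^{1+O(1/k)}$ expected time a random hop tree and its demand $\sum_jD_j$, where $D_j$ consists of the hops of level $j$. For some $\Lambda=O(k\log^2n)$ and $\Gamma=O(k\log n)$:
\begin{enumerate}
\item $D_j$ has $m^{1+O(1/k)}$ pairs, each at $\rho_\omega$-distance at most $\Delta_j$;
\item the amount of $D_j$ incident to any token is at most $\Lambda/(m\Delta_j)$;
\item $\sum_j\Delta_j|D_j|\le\Gamma$.
\end{enumerate}
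\end{lemma}
\begin{proof}
Write $\rho=\rho_\omega$. Apply Lemma~\ref{lem:lists} until all the lists have length $O(\log n)$, and \emph{fix} this ordering.

\emph{The tree.} Choose $\theta$ uniformly in $[1,2)$. Let $y_j(x)$ be the first vertex in the ordering within distance $\theta2^j$ of $x$. It belongs to $L(x)$. The nodes of level $j$ are the classes of vertices that agree on $y_i$ for all $i\ge j$, and the common value of $y_j$ is the \emph{center} of the node. This is the hierarchy of~\cite{FRT}. Level $j_0$ consists of singletons, and level $3$ of $X$ alone. We take the lowest node equal to $X$ as the root.

Let $b_j(x)$ be the capacity of the edges at $x$ that leave its node of level $j$. We claim that
\begin{equation}\label{eq:b}
\sum_j2^j\,\mathbb E_\theta[b_j(x)]=O(\log n)\,\nu_\omega(x).
\end{equation}
Fix an edge $e=xx'$. If $y_i(x)\ne y_i(x')$, the earlier of these two vertices is some $y\in L(x)\cup L(x')$, and $\theta2^i$ lies between $\rho(x,y)$ and $\rho(x',y)$. For each $y$ this is an interval of length at most $\omega(e)$. Now $\theta2^i$ is uniform in $[2^i,2^{i+1})$, and these ranges are disjoint. Hence
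\[ \sum_i2^i\Pr_\theta[y_i(x)\ne y_i(x')]\le(|L(x)|+|L(x')|)\,\omega(e). \]
The edge is cut at level $j$ only if the centers differ at some $i\ge j$. Since $\sum_{j\le i}2^j\le2^{i+1}$, summing over the edges at $x$ gives~\eqref{eq:b}.

\emph{The portals.} Let $A_{j,y}$ be the set of tokens at the vertices $x$ with $y\in L(x)$ and $\rho(x,y)\le2^{j+1}$. This set does not depend on $\theta$, and has diameter at most $\Delta_j$. A token belongs to $O(\log n)$ such sets at each level. Number the tokens of a nonempty $A_{j,y}$ from $0$, and let $2^\ell$ be the largest power of two not exceeding their number. The first $2^\ell$ tokens are the \emph{targets}. Each node of level $j$ with center $y$ independently chooses a uniform target in $A_{j,y}$, and its portal is the vertex holding that target. All the tokens of $A_{j_0,x}$ lie at $x$, so leaves are their own portals.

We connect any token of $A_{j,y}$ to any target by digit fixing, as in~\cite{VB}. Divide the $\ell$ bit positions into $k$ blocks of at most $\lceil\ell/k\rceil$ bits. The first hop reduces the number of the token modulo $2^\ell$. Each of the next $k$ hops replaces one block by the corresponding block of the target. All these hops have level $j$. Only $m^{O(1/k)}$ different hops start at a token, which proves item~1.

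\emph{The sequences $W_t$.} Define
\[ \alpha(j,y,y',x)=\mathbb E_\theta\bigl[b_j(x)\cdot\mathbf 1\{y_j(x)=y,\ y_{j+1}(x)=y'\}\bigr]. \]
For a node $t$ of level $j$ with center $y$, whose parent has center $y'$, choose $x$ with probability proportional to $\alpha(j,y,y',x)$. These weights are not all zero, because $c(\partial S_t)>0$ and every tree that occurs has positive probability. Choose a uniform token at $x$. It belongs to both $A_{j,y}$ and $A_{j+1,y'}$. The sequence $W_t$ goes backwards from the target of $t$ to this token inside $A_{j,y}$, and then forwards to the target of the parent inside $A_{j+1,y'}$.

The expected total capacity of the tree edges of type $(j,y,y')$ is exactly $\sum_x\alpha(j,y,y',x)$. So the amount entering $A_{j,y}$ at a vertex $x$ is
\[ \sum_{y'}\alpha(j,y,y',x)+\sum_{y''}\alpha(j-1,y'',y,x), \]
where terms from nonexistent levels are omitted. Summed over $y$, this is at most $\mathbb E[b_j(x)+b_{j-1}(x)]$. Every entering unit makes $k+1$ hops, so~\eqref{eq:b} gives item~3.

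By~\eqref{eq:b}, the amount entering at any one token is at most $\tau=O(\log n)/(m2^j)$. After the first hop each target holds at most $2\tau$. The destination is uniform and independent of the entry token, so every later hop averages these amounts over a block, and the bound $2\tau$ persists. Thus a token is incident to an amount of at most $4(k+1)\tau$ within $A_{j,y}$. Item~2 follows.

Finally, the centers of the two ends of an edge change at only $O(\log n)$ values of $\theta$. Hence all the nonzero values of $\alpha$ can be computed in $\tilde O(m)$ time. The amounts of the hops are then computed block by block.
\end{proof}

Fix the family $\mathcal L$ and the number $Q$ of Lemma~\ref{lem:rst}, and assume its conclusion holds. We next adjust the lengths so that the hops cannot overload a cut in $\mathcal L$. Define two linear, monotone operations on length functions:
\[ (\Phi\omega)(e)=\sum_{S\in\mathcal L:\ e\in\partial S}\frac{\nu_\omega(S)}{4Q\,c(\partial S)},\qquad
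\overline\omega=\sum_{i=0}^{\lceil\log_2(4m)\rceil}\Phi^i\omega . \]
Both take $\tilde O(m)$ time.

\begin{lemma}\label{lem:closure}
Suppose $c(e)\omega(e)\ge1/m$ for all $e$, and $\vol(\omega)\le4$. Then $\overline\omega$ is admissible, and the demand $D$ that Lemma~\ref{lem:hop} constructs from $\overline\omega$ satisfies $D(S)\le16\Lambda Q\,c(\partial S)$ for all $S\in\mathcal L$.
\end{lemma}
\begin{proof}
For any lengths $z$ we have $\vol(\Phi z)=\sum_S\nu_z(S)/(4Q)\le\vol(z)/2$. So $\vol(\overline\omega)\le8$. The first term omitted from the sum defining $\overline\omega$ has volume at most $1/m$, and is therefore pointwise at most $\omega$. Hence $\Phi\overline\omega\le\overline\omega$.

It follows that every edge of $\partial S$ has $\overline\omega$-length at least $\sigma=\nu_{\overline\omega}(S)/(4Q\,c(\partial S))$. Thus $D_j(S)=0$ when $\Delta_j<\sigma$. At the other levels, counting the tokens in $S$ gives $D_j(S)\le2\Lambda\nu_{\overline\omega}(S)/\Delta_j$. The sum over $j$ is at most $4\Lambda\nu_{\overline\omega}(S)/\sigma$, as claimed.
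\end{proof}

Put $\delta=m^{-(2C_0+1)/k}$. The following lemma is one iteration of the final algorithm.

\begin{lemma}\label{lem:oracle}
Suppose $c(e)\omega(e)\ge1/m$ for all $e$, and $\vol(\omega)\le3$. In $m^{1+O(1/k)}$ expected time we can construct a random hop tree, and route part of its demand with loads $f$, leaving a remainder $D'$, such that
\begin{align}
\sum_e\omega(e)f(e)&\le k^{O(k)}\log n, & \langle D',\rho_\omega\rangle&\le\delta,\label{eq:cost}\\
f(e)&\le Wc(e)\quad(e\in E), & D'(S)&\le Wc(\partial S)\quad(S\in\mathcal L).\label{eq:width}
\end{align}
Here $W=m^{O(1/k)}$ does not depend on $\omega$.
\end{lemma}
\begin{proof}
Put
\[ R'=1+\bigl\lceil128kJ^2\Lambda(32m)^{1/k}/\delta\bigr\rceil,\qquad \eta=\frac{\delta}{2k\Gamma R'} . \]
Both $R'$ and $1/\eta$ are $m^{O(1/k)}$.

We work in rounds. In round $t$, apply Lemma~\ref{lem:hop} to the lengths
\[ \omega_t=\overline{\omega+z_1+\dots+z_{t-1}}. \]
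Skip the levels with $\Delta_j|D_j|\le\delta/(2J)$. At every other level, apply Theorem~\ref{thm:route} to $D_j$, with lengths $\omega_t$, threshold $h=2k\Delta_j$, and accuracy $\eta$. Let $z_t$ be the sum of the returned lengths. Say that level $j$ \emph{fails} if $\Delta_j|D_j^{\rm sep}|>\delta/(2J)$. Stop as soon as no level fails.

We have $\vol(z_t)\le2k\eta\Gamma\le1/R'$. So Lemma~\ref{lem:closure} applies throughout the first $R'$ rounds. We claim that the process stops within these rounds.

Fix a level $j$. In each round $t$ in which it fails, take a maximal matching $M_t$ of tokens among the pairs of $D_j^{\rm sep}$. Every such pair touches $M_t$, so item~2 of Lemma~\ref{lem:hop} gives
\[ |M_t|\ge\frac{|D_j^{\rm sep}|}{2\Lambda/(m\Delta_j)}\ge\frac{\delta m}{4J\Lambda}. \]
Since $\omega_{t+1}\ge\omega_t+z_t$, the pairs of $M_t$ are at $\rho_{\omega_{t+1}}$-distance at least $2k\Delta_j$. The pairs of any later matching $M_{t'}$ are at distance at most $\Delta_j$ under $\omega_{t'}$, and therefore also under $\omega_{t+1}\le\omega_{t'}$. So no pair of $M_t$ is joined by fewer than $2k$ edges of later matchings. Apply Lemma~\ref{lem:match} to the matchings in \emph{reverse} order, with $r=k$, on the at most $32m$ tokens of the last round. It shows that level $j$ fails at most $128kJ\Lambda(32m)^{1/k}/\delta$ times. Summing over the levels proves the claim.

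Return the hop tree and the routing of the last round $t$. A walk of level $j$ has $\omega_t$-length at most $k^{O(k)}\Delta_j$, and $\omega\le\omega_t$. Item~3 of Lemma~\ref{lem:hop} gives the first inequality in~\eqref{eq:cost}. The skipped levels and the separated parts together contribute at most $\delta/2$ to $\langle D',\rho_\omega\rangle$. The parts $D_j^{\rm err}$ contribute at most $\eta\Gamma\le\delta/2$. This gives the second inequality. Finally,~\eqref{eq:width} follows from Theorem~\ref{thm:route}, summed over the $J$ levels, and from Lemma~\ref{lem:closure}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We run multiplicative weights simultaneously on $E$ and on $\mathcal L$. Each set has at most $M=2m+2$ elements, and all weights start at $1$. Let $\lambda$ denote the weights, normalized to have sum $1$ on each of the two sets. In each of $Z=\lceil W\ln M/\delta\rceil$ iterations, apply Lemma~\ref{lem:oracle} to
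\[ \omega(e)=\frac1{m\,c(e)}+\frac{\lambda(e)}{c(e)}+\sum_{S\in\mathcal L:\ e\in\partial S}\frac{\lambda(S)}{c(\partial S)}, \]
which has volume $3$. Put $u(e)=f(e)/c(e)$ and $u(S)=D'(S)/c(\partial S)$. By~\eqref{eq:width} these numbers lie in $[0,W]$. Multiply each weight by $1+u/W$.

A path must cross $\partial S$ for every $S$ separating its ends. Hence~\eqref{eq:cost} gives
\[ \sum_e\lambda(e)u(e)\le k^{O(k)}\log n,\qquad \sum_S\lambda(S)u(S)\le\langle D',\rho_\omega\rangle\le\delta . \]
Consider either set, and let $B$ be the corresponding upper bound. The final total weight is at most $Me^{ZB/W}$. An element whose values of $u$ average $\bar u$ has final weight at least $2^{Z\bar u/W}$. Therefore $\bar u\le2(B+\delta)$.

Our random hop tree is that of a uniformly chosen iteration, so its demand is the average of the $Z$ demands. We have just shown that the average of the routed parts has congestion $k^{O(k)}\log n$, and that the average remainder $\bar D$ satisfies $\bar D(S)\le4\delta\,c(\partial S)$ for all $S\in\mathcal L$. By Lemma~\ref{lem:rst}, a routing of $\bar D$ with congestion $1$ exists under the capacities $c'=4\delta Qc$.

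It remains to route $\bar D$ explicitly. Apply Theorem~\ref{thm:route} with capacities $c'$, zero lengths, $h=1$, and $\eta=1/4$. There are $m^{1+O(1/k)}$ pairs, so $N\le m^2$ when $k$ is large enough. With volumes measured by $c'$,
\[ |D^{\rm sep}|\le\langle\bar D,\rho_z\rangle\le\vol(z)\le|\bar D|/4. \]
Thus at least half of the demand is routed. Repeat on the rest. After $O(\log n)$ repetitions the remaining amount is at most $1$, and we route it on a fixed spanning tree. Under the original capacities, this stage adds congestion at most
\[ O(\log n)\cdot m^{2C_0/k}\delta Q+1\le2 . \]

The entire demand is now routed with congestion $k^{O(k)}\log n$, in $m^{1+O(1/k)}$ expected time. Taking $k=\Theta(1/\varepsilon)$ gives the stated bounds.

To sample a tree, choose an iteration and $\theta$, and read the hierarchy from the lists. It has $O(n\log n)$ nodes. Each walk consists of $k^{O(k)}$ stored paths or paths of the spanning tree, and is selected by $O(k)$ binary searches in precomputed tables. The total time is $O(m\log^2n)$.
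\end{proof}

\section{Applications}\label{sec:apps}

Let $T$ be the random tree of Theorem~\ref{thm:main}, and let $q=O(C_\varepsilon\log n)$ bound its congestion. The deductions below are those of~\cite{R08}, with attention to the running time.

\begin{proof}[Proof of the first part of Theorem~\ref{thm:apps}]
Route a pair by concatenating the walks along its path in $T$. If a demand $D$ has a routing of congestion $1$, then $D(S_t)\le c(\partial S_t)$ for every node $t$. So our routing puts expected load at most $\mathbb E[\load_T(e)]\le q\,c(e)$ on each edge $e$.

A query does not need the whole tree. Once the iteration and $\theta$ are chosen, the lists of the two endpoints determine the levels and centers of the $O(\log n)$ nodes on their path. The distributions of the portals and walks of these nodes depend only on this information. Each node takes $O(\log n)$ time to process, and the stored paths are listed in $O(\log n)$ time per edge.
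\end{proof}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:apps}]
First replace $G$ by a graph with $O(n\log n)$ edges that preserves all cuts up to a constant factor. This takes $\tilde O(m)$ time~\cite{BK}.

For $S\subseteq X$, consider the colorings of the nodes of $T$ by $0$ and $1$ in which the leaves colored $1$ are exactly $S$. Let $\cut_T(S)$ be the minimum total capacity of the bichromatic edges. Then
\[ c(\partial S)\le\cut_T(S),\qquad \mathbb E[\cut_T(S)]\le q\,c(\partial S). \]
The first inequality holds because every edge of $\partial S$ lies in $\partial S_t$ for some bichromatic tree edge. For the second, color each node according to its portal; the walk of a bichromatic edge then crosses $\partial S$. By Markov's inequality, it suffices to sample $O(\log n)$ trees, minimize $\cut_T(S)$ over $|S|=s$ within a constant factor in each, and return the best set.

Make $T$ binary by inserting balanced trees with edges of infinite capacity. Its depth is $d=O(\log^2n)$. For each node and each color of that node, keep an array giving the minimum cost within its subtree for every number of leaves colored $1$. The arrays of a node are obtained from those of its children by $(\min,+)$ convolutions. The arrays at each depth have total length $O(n)$.

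We approximate a convolution by scaling. For each power of two $B$ from $1$ up to a polynomial bound on the costs, discard the entries above $B$, and round the others up to multiples of $B/(4d)$. Only $O(d)$ values remain, so the convolution of the rounded arrays is a product of bivariate polynomials, computable in near-linear time. Take the entrywise minimum over $B$. Zero is computed exactly. A value $v\ge1$ is overestimated by at most $v/d$, as the choice $v\le B<2v$ shows.

The total error is a factor of at most $(1+1/d)^d<3$, and the time is $\tilde O(n)$. A set attaining the computed bound is recovered from the root down, by scanning the arrays of the children for the best split.
\end{proof}

\end{document}
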